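\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Fivefold flops via the space of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

How small the center of a flop can be depends on the dimension of the variety. On a smooth variety of dimension $n$, a rational curve of canonical degree zero moves in a family of dimension at least $n-3$, and this forces the center of a flop to have dimension at least $(n-1)/2$. Every threefold flop attains the bound. It is next attained in dimension five, by flops whose center is a surface. This paper classifies those flops.

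The threefold case is very rich. Besides Atiyah's flop \cite{At} and the pagodas of Reid \cite{Re}, there are flops of higher length, first found by Laufer \cite{La}. Katz and Morrison \cite{KaM} sorted these into six families. Curto and Morrison \cite{CM} proposed that each family is pulled back from a universal flop, obtained by blowing up a maximal Cohen--Macaulay module, and proved this for lengths $1$ and $2$. Their conjectures were taken up in \cite{GI,Kar}, and Brown and Wemyss \cite{BW} have recently classified smooth threefold flops.

Beyond dimension three, the classification theorems for small contractions assume something other than crepancy alone. Kawamata \cite{Ka89} treated fourfolds with negative canonical class, and Occhetta \cite{Oc} treated such fivefolds when the fibers are smooth and the anticanonical bundle is relatively spanned. Wierzba and Wi\'sniewski \cite{WW} proved that small contractions of symplectic fourfolds give Mukai flops; see \cite{CMSB,LL} for the symplectic case in higher dimensions. Li \cite{Li} classified, up to dimension five, the $K$-equivalences which are resolved by one smooth blowup. When the center is as small as possible, its \emph{normalization} is well understood \cite{CMSB,HN}. The difficulty is to pass from there to the center itself and to its neighborhood, where in the crepant case one must expect analogues of Laufer's examples.

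We show that there are no such analogues in dimension five. With no assumption on the surface, which might have been reducible, non-normal or embedded with high multiplicity, the center is a disjoint union of planes, and near each plane the flop is a pagoda. Thus there is a single universal flop, and it has length $1$. Two consequences are the derived equivalence conjectured by Bondal and Orlov for these flops, and a form of the theorem of Wierzba and Wi\'sniewski with no symplectic hypothesis: only one isolated Gorenstein fourfold singularity with a projective small resolution is smoothable.

The proof studies the scheme of lines in the center. It has the expected dimension, so it is a local complete intersection, and its socle is a line bundle on the dual plane. Riemann--Roch computes the degree of this bundle, while the nilpotent structure bounds the degree from below. The two estimates conflict unless the flop is a pagoda. For a threefold the scheme of lines is zero-dimensional, and no such constraint arises. The pairing of rational curves with vanishing theorems goes back to \cite{Ka89}, and the local equations of the space of curves are also exploited in \cite{WW}.

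In section \ref{s1} we describe the pagodas and state the results. Section \ref{s2} uses multiplier ideals to restrict the center and its thickenings. Section \ref{s3} introduces the scheme of lines and bounds the degree of its socle. Non-normal centers are excluded in section \ref{s4}, and the conormal bundle is determined in section \ref{s5}. Section \ref{s6} completes the proofs.

\section{Pagodas}\label{s1}

We work over $\C$. A \emph{crepant contraction} is a projective birational morphism $f:Y\to X$ from a smooth quasi-projective variety to a normal one, such that $K_Y$ has degree zero on all contracted curves. Its \emph{center} is its exceptional locus.

For $d,k\ge1$, put
\begin{equation}
Y_{d,k}=\Big\{(x,y,t)\in(\C^{d+1}\setminus0)\times\C^{d+1}\times\C\ \Big|\ \sum x_iy_i=t^k\Big\}\Big/\C^*,
\end{equation}
where $x,y,t$ have weights $1,-1,0$. This is a smooth variety of dimension $2d+1$. The functions $w_{ij}=x_iy_j$ and $t$ define a crepant contraction onto
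\begin{equation}
X_{d,k}=\{(w,t)\mid \operatorname{rank}w\le1,\ \tr w=t^k\}.
\end{equation}
Its center is the copy of $\PP^d$ given by $y=t=0$. The conormal bundle is $\cO(1)^{\oplus(d+1)}$ if $k=1$, and $\cO\oplus T_{\PP^d}$ if $k\ge2$. Exchanging $x$ and $y$ gives the flop. The case $k=1$ is the standard flop, the divisor $t=0$ is $T^*\PP^d$, and for $d=1$ we recover Reid's examples. We call all of these contractions \emph{pagodas}.

\begin{conjecture}
If $d\ge2$, every crepant contraction in dimension $2d+1$ with center of dimension $d$ is locally analytically a pagoda.
\end{conjecture}

\begin{maintheorem}
The conjecture holds for $d=2$. That is, let $f:Y\to X$ be a crepant contraction of a smooth fivefold whose center has dimension at most $2$. Then each connected component of the center is isomorphic to $\PP^2$, and near it $f$ is analytically isomorphic to $Y_{2,k}\to X_{2,k}$ for some $k\ge1$.
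\end{maintheorem}

\begin{remarks}\quad
\begin{enumerate}
\item The corresponding statement is false for $d=1$. We do not prove it for $d\ge3$.
\item The pagoda $Y_{2,k}$ is the pullback of $\tr w:Y_{2,1}\to\C$ by $t\mapsto t^k$. In this sense the standard flop is universal.
\item In any dimension $n\ge5$, suppose that a crepant contraction has fibers of dimension at most $2$ and a center of codimension at least $3$. Cutting by $n-5$ general hyperplanes of the base, we see that it is a pagoda in the directions transverse to the image of the center.
\end{enumerate}
\end{remarks}

\begin{theorem}\label{thm:flop}
In the situation of the Main Theorem, the flop $Y^+$ is smooth. Locally analytically on $X$, both $Y$ and $Y^+$ are blowups of maximal Cohen--Macaulay modules of rank $1$. The kernel $\cO_{Y\times_XY^+}$ induces an equivalence $D^b(Y)\cong D^b(Y^+)$.
\end{theorem}

\begin{theorem}\label{thm:four}
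An isolated Gorenstein fourfold singularity which admits a projective small resolution is smoothable if and only if it is the contraction of the zero section of $T^*\PP^2$.
\end{theorem}

\section{The center and its thickenings}\label{s2}

From now on $f$ is as in the Main Theorem, and $L$ is an ample line bundle on $Y$. The first lemma is of a well-known kind (compare \cite{Ka89,WW,HN}).

\begin{lemma}\label{lem:plane}
Each irreducible component of the center is a surface which is contracted to a point, and its normalization is $\PP^2$.
\end{lemma}

\begin{proof}
Each component is covered by contracted rational curves \cite{Ka91}. Take such a curve through a very general point, with $L$-degree $\delta$ as small as possible. It moves in a family of dimension at least $2$ \cite[II.1]{Ko}, whose members are contracted and so stay in the component. The component is therefore a surface mapping to a point.

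Let $S$ be a resolution of this surface. A general member of the family lifts to a nef curve $C\subset S$ with $-K_S\cdot C\ge3$ and $L\cdot C=\delta$. For $u$ slightly less than $3/\delta$, the divisor $K_S+uL$ is not pseudoeffective. Since $L$ is nef, its minimal model program contracts $(-1)$-curves and ends in a Mori fiber space. A conic bundle would give a covering family of rational curves of degree less than $2/u<\delta$. So we reach $\PP^2$, and general lines have degree less than $3/u$, hence exactly $\delta$. If $L$ were positive on a curve contracted to a point of $\PP^2$, the lines through that point would have smaller degree. Thus $L$ is pulled back from $\PP^2$, which is therefore the normalization.
\end{proof}

After shrinking, we may assume that $X$ is affine, that the center is a single fiber $F=f^{-1}(0)$ with its reduced structure, and that $K_Y$ is trivial. Coherent sheaves on $Y$ have no $H^3$, so $H^2$ is right exact.

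A semismall morphism from a smooth projective $n$-fold satisfies $R^qf_*\Omega^p=0$ for $p+q>n$ \cite[\S2]{dCM}. Our $f$ has a smooth projective compactification with the same center, and $\Omega^4_Y\cong T_Y$. Hence
\begin{equation}\label{eq:nakano}
H^2(Y,T_Y)=0.
\end{equation}

\begin{lemma}\label{lem:chain}
There are ideals $\cO_Y=J_0\supset J_1\supset\cdots$, cosupported in $F$, with the following properties.
\begin{enumerate}
\item $H^i(Y,J_n)=0$ for $i>0$.
\item Every ideal cosupported in $F$ contains some $J_n$.
\item Either $J_n/J_{n+1}$ has support of dimension at most $1$, or it is the direct image of a torsion-free sheaf $G$ on the normalization of a component of $F$, with $H^i(G(k))=0$ for $i>0$ and $k\ge0$. In the latter case $G(2)$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a log resolution $W\to X$ which is the blowup of an ideal cosupported at $0$, and which dominates both $Y$ and the blowup of $0$. Write $\mu:W\to Y$. There is an exceptional $\mathbb R$-divisor $A$ with $-A$ ample over $X$, whose coefficients are positive and linearly independent over $\mathbb Q$. The $J_n$ are the successive values of the multiplier ideal $\mu_*\cO_W(K_W-\lfloor cA\rfloor)$ as $c$ increases from $0$.

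Kawamata--Viehweg vanishing gives (1). For large $c$ the ideal lies in the integral closure of a high power of the ideal of the fiber, which gives (2). Only one coefficient of $\lfloor cA\rfloor$ jumps at a time, say that of $E$. By relative vanishing, the corresponding quotient is
\[
\mu_*\cO_E(K_E-\lfloor cA\rfloor|_E).
\]
Here $-\lfloor cA\rfloor|_E$ is the sum of an ample divisor and a fractional normal crossing boundary. If $\mu(E)$ is a surface, then $E$ maps to its normalization $\PP^2$, and Kawamata--Viehweg vanishing on $E$ gives the vanishing in (3). The last assertion is Castelnuovo--Mumford regularity.
\end{proof}

Let $n$ be the first index for which $J_n/J_{n+1}$ is supported on a surface, and call this surface $F_1$. We work with this component until section \ref{s6}. Let $I$ be its ideal, let $\nu:P=\PP^2\to F_1$ be its normalization, and let $g:P\to Y$ be the induced map.

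\begin{lemma}\label{lem:first}
We have $H^1(\cO_{F_1})=H^2(\cO_{F_1})=0$. The conductor of $\nu$ is $\cO_P(-D)$ for a divisor $D$ of degree at most $2$. The subscheme $\bar D\subset F_1$ defined by the conductor satisfies $H^1(\cO_{\bar D})=0$.
\end{lemma}

\begin{proof}
The scheme $Z$ defined by $J_n$ has dimension at most $1$, and $H^1(\cO_Z)=0$ by Lemma \ref{lem:chain}(1). Hence $H^1$ of the structure sheaf vanishes for all subschemes of $Z$. The sheaf $G=J_n/J_{n+1}$ embeds in $\cO_{F_1}$ with quotient $\cO_{Z\cap F_1}$, which gives the first assertion.

It follows that $F_1$ is $S_2$: the cokernel of its $S_2$-ification has finite length and injects into $H^1(\cO_{F_1})$. So the conductor is divisorial. It contains the $\cO_P$-module $G$, so $\bar D\subset Z$. Finally $\deg D\le2$ because $G(2)$ has a nonzero section.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $Z\subset Y$ be a subscheme with support $F_1$ and no embedded components. Suppose that the annihilator of $I$ in $\cO_Z$ embeds in $g_*\cO_P(k)$. Then $k\ge-2$, and if $k=-2$ the embedding is onto.
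\end{lemma}

\begin{proof}
Take the last $J_n$ with nonzero image in $\cO_Z$. Then $J_n/J_{n+1}$ is supported on $F_1$ and is killed by $I$. We obtain a nonzero map $G\to\cO_P(k)$ which factors through the annihilator, and $G(2)$ is globally generated.
\end{proof}

Let $V$ be the kernel of $g^*\Omega^1_Y\to\Omega^1_P$. It is reflexive, hence a vector bundle of rank $3$. If $g$ is unramified in codimension one, then $c_1(V)=3$.

Call a rank $3$ bundle $E$ on $P$ \emph{admissible} if $H^0(E(-3))=0$ and $E$ has no nonzero map to $\cO(k)$ for $k\le-3$. The bundle $V$ is admissible. Indeed, \eqref{eq:nakano} gives $H^2(P,g^*T_Y)=0$, and Serre duality turns this into $H^0(g^*\Omega^1_Y(-3))=0$. For the second condition, apply Lemma \ref{lem:thick} to the subscheme defined by the kernel of $I\to g_*V\to g_*\cO(k)$.

The \emph{type} of a bundle is its splitting type $a_1\ge a_2\ge\cdots$ on a general line. By the Grauert--M\"ulich theorem \cite[II.2]{OSS}, a gap $a_i-a_{i+1}\ge2$ is induced by a subsheaf of type $(a_1,\dots,a_i)$.

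\begin{lemma}\label{lem:types}
Let $E$ be admissible.
\begin{enumerate}
\item If $c_1(E)=3$, its type is $(1,1,1)$, $(2,1,0)$, $(2,2,-1)$ or $(3,2,-2)$.
\item If $c_1(E)=1$, its type is $(1,0,0)$, $(1,1,-1)$, $(2,0,-1)$ or $(2,1,-2)$, and $\ch_2(E(-1))\le5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility forbids a gap after $a_1$ when $a_1\ge3$, and a gap before $a_3$ when $a_3\le-3$. This leaves the listed types.

The last claim follows from the general inequality $2\ch_2(E)\le\sum a_i^2$, applied to $E(-1)$. To see this inequality, blow up a general point and take the Harder--Narasimhan filtration relative to the ruling. Up to finite colength, its pieces are twists by $\cO(a_i)$ of bundles on the base, say of degrees $e_i$. Thus $2\ch_2(E)\le\sum a_i^2+2\sum a_ie_i$, the last sum running over the pieces. As $E$ is trivial on the exceptional curve, the partial sums of the $e_i$ are at most $0$ and their total is $0$. Hence $\sum a_ie_i\le0$.
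\end{proof}

\section{The space of lines}\label{s3}

Let $q$ and $\pi$ be the projections of the flag variety to $P$ and to the dual plane. Put $H=\pi_*q^*\cO(1)$, so that $\pi_*q^*\cO(a)=\Sym^aH$ for $a\ge0$. We measure degrees on the pencil $\Pi$ of lines through a general point $p\in P$. For example $H|_\Pi=\cO\oplus\cO(1)$, where the second summand consists of the linear forms vanishing at $p$.

The lines not contained in $g^{-1}(\operatorname{Sing}F)$ form an open set $U$ of the dual plane, with finite complement. For $l\in U$, the map $g|_l$ is birational onto its image, and it determines $l$. Any small deformation of this map is contracted by $f$ and meets $F_1\setminus\operatorname{Sing}F$. It therefore lifts to a curve of the same degree in $P$, that is, to a line. Also $dg$ is generically injective along $l$, so $U$ is unramified over the moduli space of unparametrized maps $\PP^1\to Y$. This moduli space thus has an open subspace $M$ with $M_{\rm red}=U$.

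Since $M$ has the expected dimension $2$, it is a local complete intersection, and its tangent complex is the usual deformation complex. In particular it has no embedded components. Let $\cJ$ be its nilradical, let $N$ be the cokernel of $T_P\to g^*T_Y$, and put $\cC=R\pi_*q^*N$. Then $\cC$ is the relative tangent complex of $U\subset M$, up to shift. Concretely, $M$ is locally cut out of $U\times\C^e$ by $e$ equations vanishing on $U\times0$, and $\cC$ is the complex $\cO^e\to\cO^e$ given by their linear parts. In particular
\[
\cN:=(\cJ/\cJ^2)^\vee=\pi_*q^*N.
\]

The \emph{socle} of $M$ is the annihilator $\cS$ of $\cJ$. By duality it is the line bundle
\[
\cS=\omega_U\otimes\omega_M^{-1}=\det\cC=\cO_U(s)
\]
for some integer $s$. Over $\Pi$ the universal line is a divisor of type $(1,1)$ in $P\times\Pi$, so $s=\chi(N(-1))$. Since $N$ has rank $3$ and $c_1(N)=-3$, Riemann--Roch gives
\begin{equation}\label{eq:s}
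s=\ch_2(N(1))=\ch_2(g^*T_Y)-3.
\end{equation}

Let $j\ge0$ be the largest integer with $\cJ^j\ne0$. Then $\cJ^j\subset\cS$, and multiplication defines a nonzero section
\begin{equation}\label{eq:phi}
\Phi\in H^0(U,\Sym^j\cN\otimes\cO(s)).
\end{equation}
This section is the source of all our lower bounds for $s$.

\begin{lemma}\label{lem:eval}
Let $E$ be a vector bundle on $P$, let $\cT\subset\pi_*q^*E$ be a locally free subsheaf on $U$, and let $\Psi$ be a section of $\Sym^j\cT\otimes\cO(m)$. If $\Psi$ has nonzero image in $H^0(l,\Sym^jE)$ for general $l$, then $m\ge0$. This applies to every $\Psi\ne0$ if, for general $l$, the sections in $\cT_l$ lie in a subsheaf of $E|_l$ of the form $\cO^{\oplus b}$ or $\cO(1)\oplus\cO^{\oplus b}$.
\end{lemma}

\begin{proof}
Evaluation at $p$ gives a nonzero section of $\Sym^jE_p\otimes\cO_\Pi(m)$. For the second statement, note that multiplication of sections is injective on $\Sym^jH^0(\cO(1)\oplus\cO^{\oplus b})$ over $\PP^1$.
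\end{proof}

For the rest of this section, assume that $g$ is unramified in codimension one. Then $N\subset V^\vee$, with equality away from a finite set.

Suppose that $V$ has type $(2,2,-1)$ or $(3,2,-2)$. Put $a=1$ or $a=2$ respectively, and $B=\cO(-a)$. The gap gives a map $V\to B$, surjective away from a finite set. Let $V'$ be its kernel. Remove finitely many points of $P$, so that $g$ is an immersion and $V\to B$ is onto, and work in the formal neighborhood of $P$ along $g$. Let $I_1$ be the ideal of $P$ there, and let $I_2$ be the kernel of $I_1\to B$.

Suppose inductively that we have an ideal $I_j$, locally of the form $(y_1,y_2,z^j)$ where $I_1=(y_1,y_2,z)$. The bundle $V_j=I_j/I_1I_j$ is an extension
\begin{equation}\label{eq:Vj}
0\to B^j\to V_j\to V'\to0,
\end{equation}
and it extends to a bundle on all of $P$. If a map $V_j\to\cO(k)$ is nonzero on $B^j$, its kernel defines a generically curvilinear thickening of $F_1$. Lemma \ref{lem:thick} then gives $k\ge-2$. As $V'$ is positive on general lines and $H^0(V'(-3))=0$, it follows that $V_j$ is admissible.

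If \eqref{eq:Vj} splits on a general line, the Grauert--M\"ulich theorem gives a retraction $V_j\to B^j$ away from finitely many points. In that case $aj\le2$, and we define $I_{j+1}$ as the kernel of $I_j\to B^j$.

Let $(\Lambda,\fm)$ be the local ring of $M$ at its generic point $l$, with a chosen coefficient field. Its tangent space is $H^0(l,B^{-1})$.

\begin{lemma}\label{lem:equation}
For some $j\ge2$ with $a(j-1)\le2$, there is a nonzero linear form $h$ on $H^0(l,B^{-j})$ such that the polynomial $\lambda\mapsto h(\lambda^j)$ on the tangent space is zero in $\fm^j/\fm^{j+1}$.
\end{lemma}

\begin{proof}
Take the first $j\ge2$ for which \eqref{eq:Vj} does not split on $l$. Then $a(j-1)\le2$.

The universal map over $\Lambda$ pulls $I_i$ back into $\fm^i$ for $i\le j$. Indeed, if this holds for some $i<j$, we get a map $V_i|_l\to\cO_l\otimes\fm^i/\fm^{i+1}$. It kills the positive subbundle $V'|_l$, and this is the claim for $i+1$.

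For $i=j$, each linear form on $\fm^j/\fm^{j+1}$ therefore gives a section of $V_j^\vee|_l$. Viewed in $\Sym^jH^0(l,B^{-1})$, the linear form multiplies out to the restriction of this section to $B^j$. The summands of $V'|_l$ have degree at least $2$, so Serre duality shows that the nonzero extension class induces a nonzero map $H^0(l,B^{-j})\to H^1(l,V'^\vee)$. We may thus choose $h\ne0$ vanishing on the image of $H^0(l,V_j^\vee)$.
\end{proof}

\begin{theorem}\label{thm:lower}
Suppose that $g$ is unramified in codimension one. Then $s\ge-2$ if $V$ has type $(3,2,-2)$, and $s\ge0$ otherwise.
\end{theorem}

\begin{proof}
For the other three types, apply Lemma \ref{lem:eval} to $\Phi$.

For type $(3,2,-2)$ we have $\cN\subset\Sym^2H$. The kernel of the multiplication map
\[
\bigoplus_j\Sym^j(\Sym^2H)\to\bigoplus_j\Sym^{2j}H
\]
is generated by the discriminant $\Delta$, a nowhere zero section of $\Sym^2(\Sym^2H)\otimes\cO(-2)$. Write $\Phi=\Delta^i\Psi$ with $\Psi$ not divisible by $\Delta$. Lemma \ref{lem:eval} gives $s+2i\ge0$, so it suffices to show that $i\le1$.

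Regard $\Phi$ as a polynomial on $H^0(l,\cO(2))^\vee$. It is a linear form on a power of $\fm$, so it is annihilated by the second order differential operator given by the quadric $\lambda\mapsto h(\lambda^2)$ of Lemma \ref{lem:equation}. If $i\ge2$, the coefficient of $\Delta^{i-2}$ in this identity shows that the quadric vanishes on $d\Delta$ along the conic $\Delta=0$. The points of this conic are the evaluations at points of $l$. At such a point, $d\Delta$ is the square of a linear form vanishing at the corresponding point of $l$. So $h$ vanishes on all fourth powers, contrary to $h\ne0$.
\end{proof}

\section{Non-normal centers}\label{s4}

In this section we show that $D=0$, so that $F_1=P$. Suppose that $D\ne0$.

If $D$ is reduced, or if $\bar D$ is not generically reduced, then $g$ is unramified in codimension one. In both cases $\cO_{F_1}$ contains, generically along $D$, a function vanishing to order exactly one and a function which is not constant on $D$. In the remaining case $D=2D_0$ for a line $D_0$, and $\bar D$ is integral. We call this the \emph{cuspidal} case.

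\begin{lemma}\label{lem:double}
Suppose that $D$ is a line, or that we are in the cuspidal case. Then $\bar D\cong\PP^1$, and $D\to\bar D$ has degree $2$ or $3$. Moreover, no surjection $I\to\nu_*\cO(-2)$ carries $I\cap I_{\bar D}^2$ into $\nu_*\cO(-2)(-D)$ at the generic point of $\bar D$.
\end{lemma}

\begin{proof}
The curve $\bar D$ is integral and $H^1(\cO_{\bar D})=0$, so it is $\PP^1$. The degree $m$ of $D\to\bar D$ is at least $2$, by the definition of the conductor. The conormal bundle of $\bar D$ in $Y$ has rank $4$ and degree $2$. It maps onto the conormal sheaf of $\bar D$ in $F_1$. The latter is $\nu_*\cO_D(-D)$, a bundle of rank $m$ with no sections. So the kernel $K$, which is the image of $I$, has rank $4-m$ and positive degree. In particular $m\le3$.

A surjection as in the statement would induce a surjection from $K$ to the rank $m$ bundle $\nu_*\cO_D(-2)$. As $m\ge2$, this would be an isomorphism. But $K$ has sections and $\nu_*\cO_D(-2)$ has none.
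\end{proof}

\subsection*{The unramified case}
Since $\chi(\cO_{F_1})=1$, equations \eqref{eq:nakano} and \eqref{eq:s} give
\[
s+8=\chi(T_Y|_{F_1})\le h^0(T_Y|_{F_1}).
\]
The kernel of $H^0(T_Y|_{F_1})\to H^0(P,V^\vee)$ is the Lie algebra of $\operatorname{Aut}(F_1)\subset PGL_3$. This group has dimension at most $4$. That is clear if $D$ is a reduced conic. Otherwise $D_{\rm red}$ is a line, and it maps with degree at least $2$ to $\bar D_{\rm red}\cong\PP^1$, since $\cO_{\bar D}$ contains no nonzero ideal of $\cO_D$. The identity component then fixes two ramification points. Thus
\begin{equation}\label{eq:upper}
s\le r-4,
\end{equation}
where $r$ is the dimension of the image of $H^0(T_Y|_{F_1})$ in $H^0(V^\vee)$.

For the types $(1,1,1)$, $(2,1,0)$ and $(2,2,-1)$, the dimension of $H^0(V^\vee)$ is at most $0$, $1$ and $3$ respectively. So $s\le-1$, contrary to Theorem \ref{thm:lower}.

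For type $(3,2,-2)$, the map $I\to\nu_*B$ is onto by Lemma \ref{lem:thick}. Differentials of elements of $I_{\bar D}^2$ vanish along $D$, so Lemma \ref{lem:double} shows that $D$ is not a line. Hence $\deg D=2$. A section of $T_Y|_{F_1}$ gives a map $I\to\cO_{F_1}$. If the section has image $\lambda$ in $H^0(V^\vee)=H^0(\cO(2))$, this map has image $\lambda\cdot\nu_*B$. That is an ideal of $\cO_P$ contained in $\cO_{F_1}$, so $\lambda$ vanishes on $D$. Thus $r\le1$ and $s\le-3$, again contrary to Theorem \ref{thm:lower}.

\subsection*{The cuspidal case}
By Lemma \ref{lem:double}, the map $2D_0\to\bar D$ has degree $2$, so it is a retraction onto $D_0$. The retractions form a torsor under $H^0(\cO_{D_0}(1))$, and they are exactly the projections from points off $D_0$. In suitable coordinates, therefore,
\[
F_1=\{\eta^2=\xi^3\}\subset\PP(1,1,2,3),\qquad \nu(x_0,x_1,z)=(x_0,x_1,z^2,z^3).
\]
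This is one of the non-normal del Pezzo surfaces of \cite{Re94}. It is a local complete intersection, and $E=\nu^*(I/I^2)$ is a bundle with $c_1(E)=1$. It is admissible for the same reasons as $V$. Comparing the two embeddings of $F_1$ gives
\[
N=E^\vee+\cO(2)+\cO(3)-\cO(6)-\cO(1)
\]
in $K$-theory. By \eqref{eq:s} and Lemma \ref{lem:types},
\begin{equation}\label{eq:cusp}
s=\ch_2(E(-1))-14\le-9.
\end{equation}
We will obtain a contradiction by showing that $s\ge-2$.

Let $\cK\subset\cJ$ be the ideal of the locus of maps which factor through $F_1$. It is generated by the coefficients of the pullbacks of functions in $I$. So $\cT=(\cK/\cJ\cK)^\vee$ embeds in $\pi_*q^*E^\vee$, and $(\cJ/(\cK+\cJ^2))^\vee$ is the kernel of $\cN\to\pi_*q^*E^\vee$. The kernel of $N\to E^\vee$ is the torsion subsheaf $\cO_{D_0}(2)$, generated by $z^{-1}\partial_z$. Therefore
\[
(\cJ/(\cK+\cJ^2))^\vee=\cO_U(2).
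\]

We now compute over $\Lambda$, near the point $l\cap D_0$. There $I=(y_1,y_2,\varphi)$ with $\varphi=\eta^2-\xi^3$. After a change of the parameter $z$, the universal map has
\[
\xi=z^2+\alpha,\qquad \eta=A(\xi)+z\,C(\xi),\qquad C(\xi)=(\xi+\beta)\cdot\text{unit},
\]
where $\alpha$, $\beta$ and the coefficients of $A$ lie in $\fm$. Then
\begin{equation}\label{eq:local}
\varphi=\big(A^2+(\xi-\alpha)C^2-\xi^3\big)+2AC\,z,
\end{equation}
and the coefficients of both terms lie in $\cK$. Modulo $\cK$, this gives first $A=0$ and then $(\xi-\alpha)(\xi+\beta)^2=\xi^3$. Hence $\alpha=2\beta$ and $\beta^2=0$ modulo $\cK$. The torsion tangent vector $(\xi,\eta)+\varepsilon(2,3z)$ has $\beta=\varepsilon$, so $\beta$ generates $\fm/\cK$. We conclude that $\fm^2\subset\cK$.

Next, $A(0)^2-\alpha C(0)^2$ and $A(0)C(0)$ lie in $\fm\cK$. So \eqref{eq:local} is divisible by $z^2$ modulo $\fm\cK$. In other words, $\lambda(\varphi)$ vanishes twice at $l\cap D_0$ for every $\lambda\in\cT_l$.

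We claim that $\cT$ satisfies the last condition of Lemma \ref{lem:eval}. This is automatic unless $E$ has type $(2,1,-2)$. For that type, the sections of $E^\vee|_l$ come from a quotient $E\to\cO(-2)$, and $I\to\nu_*\cO(-2)$ is onto by Lemma \ref{lem:thick}. Generically along $\bar D$ we have $I\cap I_{\bar D}^2=(\varphi)+I_{\bar D}I$. So Lemma \ref{lem:double} shows that the image of $\varphi$ in $\cO(-2)$ vanishes to order at most $1$ along $D_0$. Every $\lambda\in\cT_l\subset H^0(l,\cO(2))$ must then vanish at $l\cap D_0$, which proves the claim.

Finally, choose $j$ maximal with $\cK^j\ne0$, and then $i$ maximal with $\cJ^i\cK^j\ne0$. We have $i\le1$, because $\fm^2\subset\cK$. The ideal $\cJ^i\cK^j$ lies in the socle, so multiplication gives a nonzero section of $\Sym^j\cT\otimes\cO(s+2i)$. Lemma \ref{lem:eval} gives $s\ge-2$, contradicting \eqref{eq:cusp}.

\section{The conormal bundle}\label{s5}

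We now know that $F_1=P$ is a smooth plane with conormal bundle $V$. So $N=V^\vee$ and $s=\ch_2(V(-1))$.

\begin{theorem}\label{thm:conormal}
The bundle $V$ is $\cO(1)^{\oplus3}$ or $\cO\oplus T_P$.
\end{theorem}

Let $\tau\ge0$ be the degree of the torsion of $R^1\pi_*q^*N$, and put
\[
\cE=(R^1\pi_*q^*N)^\vee=\pi_*q^*(V(-2))\otimes\cO(1).
\]
In a local presentation of $M$, the bundle $\cE$ consists of the equations with no linear part, taken modulo the product of the ideal of $M$ with the ideal of $U$. We have
\begin{equation}\label{eq:deg}
s=\deg\cN+\deg\cE-\tau.
\end{equation}
A map $\cO(2)\to\cE|_\Pi$ gives a section of $V(-3)$ away from $p$, hence a global one. So every line subbundle of $\cE|_\Pi$ has degree at most $1$. We prove the theorem by going through the four types.

\subsection*{Type $(1,1,1)$}
Here $\cN=\cE=0$. Since $s\ge0$, equation \eqref{eq:deg} gives $\tau=0$. So $V(-1)$ is trivial on every line through $p$, and is therefore trivial \cite[I.3.2]{OSS}.

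\subsection*{Type $(2,1,0)$}
Here $\cN=\cO(-c)$ and $\cE=\cO(e)$, with $e\le1$. Evaluation at $p$ shows that $c\ge0$. In \eqref{eq:phi} we have $j\ge1$, so $e-c-\tau=s\ge jc\ge c$. This forces $c=0$ and $e=s+\tau$.

We claim that $s=0$ if and only if $\tau=0$. If $\tau=0$, then near $\Pi$ the scheme $M$ is locally defined by a single equation $z^{j+1}=0$. So $\cS=\cJ^j$, which has degree $0$. Conversely, if $s=0$ then $\cJ^j=\cS$ in codimension one. A local analytic retraction $M\to U$ is flat of degree $j+1$. In codimension one, the $j$th power of the maximal ideal of its fiber is nonzero. So that fiber is $\C[z]/(z^{j+1})$, the sheaf $\cJ/\cJ^2$ is invertible there, and $\tau=0$.

As $s+\tau\le1$, the claim gives $e=s=0$. From $c=0$ we get a nonzero map $V\to\cO$, whose image is the ideal of a finite scheme $W$. Its kernel $V'$ is a rank $2$ bundle with $c_1(V')=3$. From $e=0$ we get $H^0(V(-2))=0$, so $V'$ is stable. Such a bundle has $c_2\ge3$, with equality only for $T_P$ \cite[II.3]{OSS}. Now
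\[
0=s=3-c_2(V')-\operatorname{length}W.
\]
So $V'=T_P$ and $W$ is empty. The extension splits because $H^1(T_P)=0$.

\subsection*{Type $(2,2,-1)$}
Here $\cN=H$ has degree $1$, and $\cE$ has rank $2$. At the generic point of $M$, let $k$ be the lowest order of an equation in a minimal presentation. By Lemma \ref{lem:equation}, $k$ is $2$ or $3$. Taking terms of order $k$ gives a nonzero rational map $\cE\dashrightarrow\Sym^kH^\vee$.

To bound its poles, diagonalize the linear parts at the generic point of a curve in $U$. The equations become $c_iu_i+(\text{higher terms})$, together with two equations without linear part, which form a basis of $\cE$. The product of the $c_i$ defines the torsion divisor. Generically we eliminate each $u_i$, replacing it by a series of order at least $2$ whose quadratic part has denominator $c_i$. This does not change the quadratic terms of the two remaining equations, and it puts at worst a denominator $c_i$ in their cubic terms. So the polar divisor has degree at most $\tau'$, where $\tau'=0$ if $k=2$ and $\tau'=\tau$ if $k=3$.

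Evaluating on the linear forms that vanish at $p$, we get a nonzero map $\cE|_\Pi\to\cO(-k+\tau')$. Its kernel has degree at most $1$. By Theorem \ref{thm:lower} and \eqref{eq:deg},
\[
0\le s\le2-k+\tau'-\tau.
\]
Hence $k=2$, $\tau=0$, and there is an exact sequence
\[
0\to\cO(1)\to\cE|_\Pi\to\cO(-2)\to0.
\]

Write $H^\vee|_\Pi=\cO\oplus\cO(-1)$, with local generators $v$ and $u$. The subbundle $\cO(1)$ maps to zero in $\Sym^2H^\vee|_\Pi$. So near $\Pi$ the scheme $M$ is locally defined in $U\times\C^2$ by two equations $f_1,f_2$ of the following kind. The leading form $Q$ of $f_1$ is a quadric which is monic in $u$ along $\Pi$. The equation $f_2$ has order at least $3$, and it generates a line subbundle $\cE'\subset\cE$ of degree $1$.

Since $M$ has dimension $2$, the equation $f_2$ is not a multiple of $f_1$. Let $i$ be its order modulo $f_1$. Its leading term modulo $f_1$ depends only on its class in $\cE'$, and so defines a nonzero map
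\[
\cE'\to\Sym^iH^\vee/Q\cdot\Sym^{i-2}H^\vee.
\]
On $\Pi$ the target has basis $v^i$, $v^{i-1}u$, so it is $\cO\oplus\cO(-1)$. There is no nonzero map from $\cO(1)$ to this bundle. So this type does not occur.

\subsection*{Type $(3,2,-2)$}
By Lemma \ref{lem:thick} the map $V\to B$ is onto, so \eqref{eq:Vj} holds on all of $P$ for $j=2$. Thus $V=V_2+\cO(-2)-\cO(-4)$ in $K$-theory. The bundle $V_2$ is admissible with $c_1=1$, and Lemma \ref{lem:types} gives
\[
s=\ch_2(V_2(-1))-8\le-3.
\]
This contradicts Theorem \ref{thm:lower}, and completes the proof of Theorem \ref{thm:conormal}.

\section{The universal flop}\label{s6}

We first show that $F_1$ is the whole center.

\begin{lemma}\label{lem:irreducible}
$F=F_1$.
\end{lemma}

\begin{proof}
By \cite{BCHM} there is a small modification $Y^+\to X$ on which the transform of $-L$ is relatively ample. As $F$ has codimension $3$ in the smooth variety $Y$, every divisor over $0\in X$ has discrepancy at least $2$. So $Y^+$ is terminal, hence smooth in codimension two. Its fiber over $0$ has no three-dimensional component, since blowing up such a component would give a divisor of discrepancy $1$. After shrinking $X$, some power $L^{-b}$ therefore has three sections with no common zero on $Y^+$.

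On $Y$, these sections vanish simultaneously exactly along $F$. So $F$ is the support of a local complete intersection, and it is locally connected in codimension one \cite{Ha}. If $F\ne F_1$, some other component thus meets $F_1$ along a curve. Its normalization $\PP^2$ contains an irreducible curve $\Gamma$ mapping into $F_1$. Let $r$ be the order of vanishing of $I$ along $\Gamma$. We get a nonzero map from the pullback of $V$ to $\cO_\Gamma(-r\Gamma)$. This is impossible, because $V$ is globally generated and $\cO_\Gamma(-r\Gamma)$ has negative degree.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For both bundles in Theorem \ref{thm:conormal}, the Euler sequence shows that $\Sym^iV(j)$ has no higher cohomology for $i\ge0$ and $j\ge-1$. So $\cO_P(1)$ extends to a line bundle $\mathcal L$ on the formal completion $\widehat Y$ of $Y$ along $F$, and sections of the sheaves $\Sym^iV(j)$ lift to $\widehat Y$. Lift a basis of $H^0(\cO(1))$ to sections $x_0,x_1,x_2$ of $\mathcal L$, and a basis of $H^0(V(-1))$ to sections $y_0,y_1,y_2$ of $I\mathcal L^{-1}$. Put $w_{ij}=x_iy_j$.

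The ring $\widehat\cO_{X,0}=H^0(\widehat Y,\cO)$ is filtered by order of vanishing along $F$, with graded ring $\bigoplus H^0(\Sym^iV)$. If $V=\cO(1)^{\oplus3}$, this graded ring is generated by the $w_{ij}$, with the $2\times2$ minors as relations. So $\widehat\cO_{X,0}$ is the complete local ring of $X_{2,1}$.

If $V=\cO\oplus T_P$, lift the section of the trivial summand to a function $t$, and choose the $y_i$ dual to the $x_i$. The graded ring is generated by $t$ and the $w_{ij}$, with the minors and $\tr w$ as relations. Hence
\[
\sum x_iy_i=\gamma(t)+\sum\gamma_{ij}\,x_iy_j,
\]
where $\gamma\in(t^2)$ and the $\gamma_{ij}$ lie in the maximal ideal. Replacing $y_i$ by $y_i-\sum_j\gamma_{ij}y_j$ reduces this to $\sum x_iy_i=\gamma(t)$. Comparing graded rings, we see that this equation and the minors generate all relations. The singularity of $X$ is isolated, so $\gamma\ne0$. After a change of coordinate, $\gamma=t^k$.

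In either case $(X,0)$ is formally, and hence analytically \cite{Ar}, isomorphic to some $X_{2,k}$. The local class group of $X_{2,k}$ is the Picard group of a neighborhood of $\PP^2$ in $Y_{2,k}$, which is $\mathbb Z$. So $X_{2,k}$ has only two nontrivial projective small modifications, namely $Y_{2,k}$ and its flop. They are exchanged by transposing $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flop}]
The flop of a pagoda is a pagoda, so $Y^+$ is smooth. On $Y_{2,k}$ the bundles $\mathcal L^{\pm1}$ have no higher cohomology, so by duality $H^0(\mathcal L)$ is maximal Cohen--Macaulay. Its generators $x_i$ embed $Y_{2,k}$ in $X_{2,k}\times\PP^2$, which exhibits $Y_{2,k}$ as its blowup. The same holds for the flop.

Whether the given kernel induces an equivalence can be checked after completing at each singular point of $X$. For $k=1$ it does, by the theorem of Bondal and Orlov \cite{BO}. For other $k$, the whole diagram is the flat base change of that one by $t\mapsto t^k$, and such a base change preserves the equivalence. A similar base change is used for Mukai flops in \cite{Ka02,Na}.
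\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
The contraction of $T^*\PP^2$ is smoothed by $\tr w:X_{2,1}\to\C$. Conversely, let $Y_0\to X_0$ be a projective small resolution with ample bundle $L_0$, and let $X$ be the total space of a one-parameter smoothing of $X_0$.

Since $X_0$ has depth $4$ and $X$ is regular away from one point, the class of $L_0$ extends to a divisor class on the completion of $X$, by the local Lefschetz theorem \cite[XI]{SGA2}. By \cite{El}, it then extends to an \'etale neighborhood in $X$. The singularity $X_0$ is terminal, so $(X,X_0)$ is purely log terminal by inversion of adjunction \cite[5.50]{KM}. By \cite{BCHM} there is a small modification $Y\to X$ on which the extended class is relatively ample.

The preimage of $X_0$ in $Y$ is normal and crepant over $X_0$. It is small over $X_0$, because $X_0$ is terminal, and $L_0$ is ample on it. So it is $Y_0$. As $Y_0$ is a smooth Cartier divisor, $Y$ is smooth near it, and the center of $Y\to X$ is the center of $Y_0\to X_0$.

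The Main Theorem now shows that this center is a plane. Its conormal bundle in $Y_0$ is the quotient of $\cO(1)^{\oplus3}$ or $\cO\oplus T_{\PP^2}$ by a nowhere vanishing section. In both cases the quotient is $T_{\PP^2}$. The argument of the Main Theorem, with the variable $t$ omitted, identifies $X_0$ with $\{\operatorname{rank}w\le1,\ \tr w=0\}$. This is the contraction of $T^*\PP^2$.
\end{proof}

\end{document}
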